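\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Comparison results for Aronsson's equation and for parabolic problems related to operators discontinuous in the gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{rema}{Remark}
\newtheorem{defi}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{lemme}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}
\maketitle

\begin{abstract}
We prove that the viscosity solutions of Aronsson's equation
$$\langle D^2u\,q,q\rangle=0,\qquad q\in\partial H(\nabla u),$$
are exactly the absolute minimizers of $\esssup H(\nabla u)$, when $H$ is coercive and is either an arbitrary convex function or a $C^1$ function with convex sublevel sets. For convex $H$, the comparison principle holds if and only if the set of minimizers of $H$ has empty interior. We also prove that the associated parabolic equation is well posed. This includes the parabolic infinity Laplace equation of an arbitrary norm.
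\end{abstract}

\section{Introduction and hypothesis}

This paper deals with Aronsson's equation
\begin{equation}\label{aron}
\langle D^2u\,q,q\rangle=0,\qquad q\in\partial H(\nabla u),
\end{equation}
in an open set $\Omega$ of $\R^N$, and with the evolution equation
\begin{equation}\label{paron}
u_t=\langle D^2u\,q,q\rangle+f(x,t),\qquad q\in\partial H(\nabla u).
\end{equation}
The Hamiltonian $H$ is either convex, with no smoothness assumption, or of class $C^1$ with convex sublevel sets.

Equation (\ref{aron}) is the Euler equation of the functional $\esssup H(\nabla u)$, and absolute minimizers are known to satisfy it. The converse was known when $H$ is $C^2$ and when $H$ comes from a norm. To our knowledge it has remained open for general convex $H$, and for $H$ of class $C^1$. We prove it in both cases (Theorem \ref{thmain}). We deduce the comparison principle for (\ref{aron}) in the convex case (Corollary \ref{coruniq}). We also obtain comparison and existence for (\ref{paron}) (Theorems \ref{thpar} and \ref{thex}).

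The first difficulty comes from the corners of $H$. There the inequalities for a subsolution and for a supersolution may involve two different vectors of $\partial H(p)$, and the usual doubling of variables gives no contradiction. We overcome this with an idea of Demengel \cite[Lemma 1]{D}, who treats operators singular at $\nabla u=0$. She moves the centre of the test function, and shows that either some translate has a nonzero gradient at its contact point, or the function being tested is locally constant.

We move the centre $a$ of the penalization, and regard the maximal value as a function $M(a)$. The alternative then makes sense for much more general singular sets. For almost every $a$, either $\nabla M(a)$ avoids the singular set, or $D^2M(a)$ vanishes in the directions normal to that set. These are the directions in which the vectors of $\partial H$ differ. The outcome is a comparison principle (Theorem \ref{thcomp}) which needs no test function adapted to the singularities.

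The second difficulty is to approximate cones by strict supersolutions. Composing a cone with a concave function sends the gradient to another level set of $H$. If $H$ is neither homogeneous nor $C^2$, the normals to that set are not sufficiently controlled. We use instead barriers whose sublevel sets are Minkowski integrals of convex bodies. Finally, a nonconvex $C^1$ Hamiltonian may have many critical points, at which the equation is void, and we show how to avoid them.

\bigskip
The subject goes back to Aronsson \cite{A}. For $H(p)=|p|^2$, Jensen \cite{J} proved both the equivalence with absolute minimality and uniqueness, and Crandall, Evans and Gariepy \cite{CEG} introduced comparison with cones. For $C^2$ Hamiltonians, the sufficiency of the equation is due to Gariepy, Wang and Yu \cite{GWY} and to Yu \cite{Y}. Uniqueness for convex $C^2$ Hamiltonians is due to Jensen, Wang and Yu \cite{JWY}.

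The necessity of the equation was proved by Barron, Jensen and Wang \cite{BJW} for smooth $H$, by Crandall, Wang and Yu \cite{CWY} for $C^1$ Hamiltonians, and by Armstrong, Crandall, Julin and Smart \cite{ACJS} for convex ones. The last paper also proves the uniqueness of absolute minimizers without using the equation. It leaves open whether the equation has other solutions.

Operators with discontinuities in the gradient away from the origin were studied by Ohnuma and Sato \cite{OS}, by Gurtin, Soner and Souganidis \cite{GSS} and by Ishii \cite{I}. Morfe and Souganidis \cite{MS} treat discontinuities compatible with a norm, in particular a polyhedral one. Our hypothesis (F2) below is modelled on the conditions in \cite{I,MS}. These works construct test functions adapted to the singular set, which restricts its geometry.

The closest result to Theorem \ref{thmain} is that of Morfe \cite{M}, who proved the equivalence for an arbitrary norm, a problem discussed in \cite{ACJ}. It concerns the elliptic equation, and Hamiltonians whose sublevel sets are all homothetic.

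Translations were also used in comparison proofs by Barles and Busca \cite{BB}, and for crystalline flows by Giga and Giga \cite{GG} and by Giga and Po\v{z}\'ar \cite{GP}. The first step of Lemma \ref{lemshift} is in the spirit of the chain rule of Ambrosio and Dal Maso \cite{AD}. The use of Hamilton--Jacobi equations and their optimal paths in the study of (\ref{aron}) is found in \cite{Y,CWY}. We do not treat Hamiltonians depending on $x$, and we claim uniqueness for (\ref{aron}) only when $H$ is convex.

\section{Notations and hypothesis}

We denote by $S$ the space of symmetric $N\times N$ matrices, and by $\overline J^{2,\pm}$ the closed semijets of \cite{CIL}. All functions are real valued. USC and LSC stand for upper and lower semicontinuous.

For a locally Lipschitz function $g$ on $\R^N$, let $\partial g(p)$ be the set of vectors $q$ such that
$$g(p+h)\geq g(p)+q\cdot h+o(|h|)\quad\text{as }h\to0 .$$
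This is the usual subdifferential if $g$ is convex, and it is $\{\nabla g(p)\}$ if $g$ is $C^1$. To a countable family $(g_i)$ of locally Lipschitz functions we associate the subspaces
$$\cN(p)=\operatorname{span}\ \bigcup_i\ \{q-q':\ q,q'\in\partial g_i(p)\}.$$
A discontinuous operator is described by two functions $F^+,F^-:\R^N\times S\to\R$, on which we make the following assumptions.

\begin{itemize}
\item[(F1)] $F^+$ is USC, $F^-$ is LSC, and both are nondecreasing in the matrix variable.
\item[(F2)] There is a family $(g_i)$ such that $F^+(p,Z)\leq F^-(p,Z)$ whenever $Z\in S$ vanishes on $\cN(p)$, that is, $Z\xi=0$ for all $\xi\in\cN(p)$.
\end{itemize}

\begin{defi}\label{defvisc}
Let $f$ be continuous. A USC function $u$ satisfies $F^+(\nabla u,D^2u)\geq f$ if $F^+(\nabla\varphi(x),D^2\varphi(x))\geq f(x)$ whenever $\varphi\in C^2$ and $u-\varphi$ has a local maximum at $x$. The inequality $F^-(\nabla v,D^2v)\leq f$ is defined in the same way for LSC functions, with local minima.
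\end{defi}
By (F1), these inequalities extend to the closed semijets.

\begin{rema}\label{remex}
If $\Sigma$ is an embedded $C^1$ submanifold and $g=\dist(\cdot,\Sigma)$, then for $p\in\Sigma$ the set $\partial g(p)$ is the unit ball of the normal space. So (F1) and (F2) hold for the semicontinuous envelopes of any locally bounded degenerate elliptic operator which is continuous for $p$ outside countably many such submanifolds, provided that on each of them the envelopes agree at the matrices vanishing on the normal space. For $\Sigma=\{0\}$ this is the classical condition $F^*(0,0)=F_*(0,0)$.
\end{rema}

Concerning the Hamiltonian $H:\R^N\to\R$ we assume the following.
\begin{itemize}
\item[(H1)] The sets $K_k=\{H\leq k\}$ are convex and bounded.
\item[(H2)] $H$ is convex, or $H$ is of class $C^1$.
\end{itemize}
In both cases $H$ is locally Lipschitz. The map $\partial H$ is locally bounded, and has a closed graph and nonempty convex values. Moreover
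\begin{equation}\label{dirder}
\lim_{t\downarrow0}\frac{H(p+t\xi)-H(p)}{t}=\max_{q\in\partial H(p)}q\cdot\xi .
\end{equation}
We say that $p$ is {\em critical} if $0\in\partial H(p)$. Set
$$A^+(p,X)=\max_{q\in\partial H(p)}\langle Xq,q\rangle,\qquad A^-(p,X)=\min_{q\in\partial H(p)}\langle Xq,q\rangle .$$
These functions satisfy (F1). They satisfy (F2) with the single function $g_1=H$, because $Zq=Zq'$ implies $\langle Zq,q\rangle=\langle Zq',q'\rangle$.

A {\em subsolution} of (\ref{aron}) is a USC function with $A^+(\nabla u,D^2u)\geq0$. A {\em supersolution} is an LSC function with $A^-(\nabla v,D^2v)\leq0$. A {\em solution} is both.

\begin{defi}
A locally Lipschitz function $u$ on $\Omega$ is an absolute minimizer if
$$\esssup_V H(\nabla u)\leq\esssup_V H(\nabla w)$$
for every open $V\Subset\Omega$ and every $w\in C(\overline V)$ which is locally Lipschitz in $V$ and equals $u$ on $\partial V$. It is an absolute subminimizer (superminimizer) if this holds for those $w$ which also satisfy $w\leq u$ ($w\geq u$).
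\end{defi}

By subtracting a linear function from $u$, translating $H$ accordingly, and subtracting a constant from $H$, we may and do assume that
$$\min H=H(0)=0 .$$
For $k\geq0$, the cone of level $k$ is $C_k(z)=\max_{p\in K_k}p\cdot z$. For $k>0$ the origin is interior to $K_k$. The polar set $P_k=\{C_k\leq1\}$ is then compact and convex, and its support function is the gauge $\gamma_k$ of $K_k$. Since $K_k=\bigcap_{\ell>k}K_\ell$, Dini's theorem gives
\begin{equation}\label{dini}
C_\ell\downarrow C_k\quad(k\geq0),\qquad \gamma_\ell\uparrow\gamma_k\quad(k>0),
\end{equation}
locally uniformly as $\ell\downarrow k$. Note also that $H=k$ on $\partial K_k$.

\begin{defi}
A USC function $u$ on $\Omega$ satisfies comparison with cones from above if, for all $k\geq0$, all open $V\Subset\Omega$ and all $b\notin V$,
$$\max_{\overline V}\,\bigl(u-C_k(\cdot-b)\bigr)=\max_{\partial V}\,\bigl(u-C_k(\cdot-b)\bigr).$$
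\end{defi}

We shall use the following standard fact.

\begin{lemme}\label{lemnormal}
Suppose that $p$ is not critical. Then $p$ lies in the closure of $\{H<H(p)\}$. If $e\neq0$ satisfies $e\cdot(p'-p)\leq0$ whenever $H(p')<H(p)$, then $e$ is a positive multiple of an element of $\partial H(p)$.
\end{lemme}

\noindent{\em Proof.} There is $\xi_0$ with $q\cdot\xi_0<0$ for all $q\in\partial H(p)$, and (\ref{dirder}) gives the first assertion.

The cone generated by $\partial H(p)$ is closed and convex. If it does not contain $e$, there is $\xi$ with $e\cdot\xi>0$ and $q\cdot\xi\leq0$ on $\partial H(p)$. After adding a small multiple of $\xi_0$ to $\xi$, the second inequality is strict. Then $H(p+t\xi)<H(p)$ for small $t>0$, which contradicts the assumption on $e$.\fin

\section{Comparison principle and barriers}

We first compare strict subsolutions with supersolutions. The open set may be unbounded.

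\begin{theo}\label{thcomp}
Assume (F1) and (F2). Let $O\subset\R^N$ be open, let $f$ be uniformly continuous on $O$, and let $c>0$. Suppose that $u$ and $-v$ are USC and bounded above in $O$, and that
$$F^+(\nabla u,D^2u)\geq f+c,\qquad F^-(\nabla v,D^2v)\leq f\qquad\text{in }O.$$
Then $\sup_O(u-v)\leq\mu$, where
$$\mu=\lim_{\delta\to0}\ \sup\{u(x)-v(y):\ x,y\in O,\ |x-y|\leq\delta,\ \dist(x,\partial O)\leq\delta\}.$$
\end{theo}

The theorem rests on the next lemma, which we prove afterwards.

\begin{lemme}\label{lemshift}
Let $u$ and $-v$ be USC and bounded above in $O$. For $\e>0$ set
$$M(a)=\sup_{x,y\in O}\Bigl\{u(x)-v(y)-\frac{|x-y-a|^2}{2\e}\Bigr\},\qquad a\in\R^N .$$
Almost every $a$ has the following property. Let $(x_n,y_n)$ be a maximizing sequence for $M(a)$ whose points stay at distance at least $\rho>0$ from $\partial O$. Then, along a subsequence, there are points with $|\hat x_n-x_n|+|\hat y_n-y_n|\to0$ and jets
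$$(p_n,X_n)\in\overline J^{2,+}u(\hat x_n),\qquad (p'_n,Y_n)\in\overline J^{2,-}v(\hat y_n),$$
which converge to limits $(p,X)$ and $(p,Y)$ such that
$$X\leq Z\leq Y\quad\text{for some $Z\in S$ vanishing on }\cN(p).$$
\end{lemme}

For $g_1(p)=|p|$ the conclusion is that either $p\neq0$ or $X\leq0\leq Y$. This corresponds to the alternative of \cite{D}.

\medskip
\noindent{\em Proof of Theorem \ref{thcomp}.} Suppose that $u(x_0)-v(x_0)>\theta>\mu$. There is $\rho>0$ such that $\dist(x,\partial O)>2\rho$ whenever $|x-y|\leq\rho$ and $u(x)-v(y)>\theta$.

Take $\e$ small, and choose $a$ with $|a|\leq\e$ which has the property of Lemma \ref{lemshift}. Then $M(a)\geq u(x_0)-v(x_0)-\e/2>\theta$. So a maximizing sequence satisfies, for $n$ large,
$$u(x_n)-v(y_n)>\theta,\qquad |x_n-y_n|\leq C\sqrt\e,$$
with $C$ independent of $\e$. If $C\sqrt\e\leq\rho$, both points stay at distance at least $\rho$ from $\partial O$, and the lemma applies. For $\e$ small and $n$ large,
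$$F^+(p_n,X_n)-F^-(p'_n,Y_n)\geq c+f(\hat x_n)-f(\hat y_n)\geq c/2 .$$
Letting $n\to\infty$, and using (F1) and then (F2), we get
$$c/2\leq F^+(p,X)-F^-(p,Y)\leq F^+(p,Z)-F^-(p,Z)\leq0,$$
a contradiction.\fin

\noindent{\em Proof of Lemma \ref{lemshift}.}

{\em Step 1: choice of $a$.} The function $M(a)+|a|^2/(2\e)$ is a finite supremum of affine functions, hence convex. For each $a$, let $P(a)+a/\e$ be its subgradient of least norm. By Alexandrov's theorem (see \cite[Theorem 14.25]{V}), for almost every $a$ there is $B\in S$ such that, with $p=P(a)$,
\begin{equation}\label{alex}
\begin{aligned}
M(a+h)&=M(a)+p\cdot h+\tfrac12\langle Bh,h\rangle+o(|h|^2),\\
P(a+h)&=p+Bh+o(|h|).
\end{aligned}
\end{equation}
At such a point, each function $G_i=g_i\circ P$ satisfies $|G_i(a+h)-G_i(a)|=O(|h|)$. By Stepanov's theorem \cite[3.1.9]{F}, a function is differentiable at almost every point where it satisfies such a bound. Hence, for almost every $a$, (\ref{alex}) holds and all the $G_i$ are differentiable at $a$.

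Fix such an $a$. If $q\in\partial g_i(p)$, then
$$G_i(a+h)-G_i(a)\geq q\cdot\bigl(P(a+h)-p\bigr)+o(|h|)=Bq\cdot h+o(|h|).$$
Therefore $Bq=\nabla G_i(a)$, which does not depend on the choice of $q\in\partial g_i(p)$. It follows that
\begin{equation}\label{kernel}
B\xi=0\quad\text{for all }\xi\in\cN(p).
\end{equation}

{\em Step 2: $M$ as a test function.} Let $\eta_n\to0$ be the difference between $M(a)$ and the value of the penalized function at $(x_n,y_n)$. The definition of $M(a+\zeta-\zeta')$ gives, for $|\zeta|,|\zeta'|<\rho$,
\begin{multline}\label{shift}
u(x_n+\zeta)-v(y_n+\zeta')\\
\leq u(x_n)-v(y_n)+\eta_n+M(a+\zeta-\zeta')-M(a).
\end{multline}
Fix $\delta\in\,]0,1[$ and put
$$\varphi(\zeta,\zeta')=p\cdot(\zeta-\zeta')+\tfrac12\langle(B+\delta I)(\zeta-\zeta'),\zeta-\zeta'\rangle+\tfrac\delta2\bigl(|\zeta|^2+|\zeta'|^2\bigr).$$
By (\ref{alex}) and (\ref{shift}), there is $r\in\,]0,\rho[$, independent of $n$, such that for $|\zeta|,|\zeta'|\leq r$
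\begin{multline*}
u(x_n+\zeta)-v(y_n+\zeta')-\varphi(\zeta,\zeta')\\
\leq u(x_n)-v(y_n)+\eta_n-\tfrac\delta2\bigl(|\zeta|^2+|\zeta'|^2\bigr).
\end{multline*}
The left side equals $u(x_n)-v(y_n)$ at the origin. So it attains its maximum at a point $(\zeta_n,\zeta'_n)$ with $|\zeta_n|^2+|\zeta'_n|^2\leq2\eta_n/\delta$, which is interior for $n$ large.

Let $\hat x_n=x_n+\zeta_n$, $\hat y_n=y_n+\zeta'_n$, and let $\mathcal A_\delta$ be the constant matrix $D^2\varphi$. The theorem of sums \cite[Theorem 3.2]{CIL} provides $X_n,Y_n\in S$ with
$$\bigl(\nabla_\zeta\varphi(\zeta_n,\zeta'_n),X_n\bigr)\in\overline J^{2,+}u(\hat x_n),\qquad
\bigl(-\nabla_{\zeta'}\varphi(\zeta_n,\zeta'_n),Y_n\bigr)\in\overline J^{2,-}v(\hat y_n),$$
$$-(1+\|\mathcal A_\delta\|)I\leq\begin{pmatrix}X_n&0\\0&-Y_n\end{pmatrix}\leq\mathcal A_\delta+\mathcal A_\delta^2 .$$
These bounds are uniform in $n$ and $\delta$. Along a diagonal subsequence with $\delta\to0$ and $\eta_n/\delta\to0$, both gradients tend to $p$, and the matrices tend to limits $X,Y$ satisfying
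\begin{equation}\label{matrix}
\langle X\xi,\xi\rangle-\langle Y\xi',\xi'\rangle\leq\langle(B+2B^2)(\xi-\xi'),\xi-\xi'\rangle
\quad\text{for all }\xi,\xi' .
\end{equation}

{\em Step 3: the matrix $Z$.} By (\ref{kernel}), the right side of (\ref{matrix}) is zero when $\xi-\xi'\in\cN(p)$. Hence
$$Q(\xi):=\sup_{w\in\cN(p)}\langle X(\xi+w),\xi+w\rangle$$
lies between $\langle X\xi,\xi\rangle$ and $\langle Y\xi,\xi\rangle$. A quadratic polynomial in $w$ which is bounded above attains its maximum. Here the maximizers solve a linear system whose right side is linear in $\xi$, so one of them can be chosen linear in $\xi$. Thus $Q$ is a quadratic form. It is invariant under translations by $\cN(p)$, so its matrix $Z$ vanishes on $\cN(p)$.\fin

We now construct barriers close to a cone. Formally, they solve the equation $\e\psi+H(\nabla\psi)=k+\e R$.

\begin{prop}\label{propbar}
Assume (H1) and (H2). Let $k,R>0$ and $U=\{x\neq0:\ C_{k+1}(x)<R\}$. There are $\Lambda>0$ and, for each $\e\in\,]0,1/R]$, an LSC function $\psi_\e$ on $U$ such that
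$$C_k\leq\psi_\e\leq C_{k+\e R},$$
with the following property. Suppose that $\varphi\in C^2$, that $\psi_\e-\varphi$ has a local minimum at $y\in U$, and let $p=\nabla\varphi(y)$. Then:
\begin{itemize}
\item[(i)] $H(p)\leq k+\e R$, $\ \gamma_k(p)\geq1$, and $p\cdot y\geq C_k(y)\,\gamma_{k+\e R}(p)$;
\item[(ii)] there is $e\in P_k\setminus\{0\}$ such that $e\cdot(p'-p)\leq0$ whenever $H(p')\leq H(p)$, and
$$\langle D^2\varphi(y)e,e\rangle\leq-\e/\Lambda .$$
\end{itemize}
\end{prop}

\noindent{\em Proof.} Since $H$ is locally Lipschitz, there is $\Lambda>0$ such that
\begin{equation}\label{lip}
H((1+\delta)p)\leq H(p)+\Lambda\delta\qquad\text{for }p\in K_{k+1},\ 0\leq\delta\leq1 .
\end{equation}
Let $\ell(s)=k+\e(R-s)$. For $0\leq s\leq s'\leq R$, let $D(s,s')$ be the compact convex set whose support function is $\int_s^{s'}\gamma_{\ell(\sigma)}\,d\sigma$. Write $D_s=D(0,s)$. Since $\gamma_{\ell(\sigma)}$ is nondecreasing in $\sigma$, we have
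\begin{equation}\label{mink}
D_{s'}=D_s+D(s,s'),\qquad (s'-s)P_{\ell(s)}\subset D(s,s')\subset(s'-s)P_{\ell(s')} .
\end{equation}
In particular $sP_{k+\e R}\subset D_s\subset sP_k$. The sets $D_s$ increase continuously with $s$, and we define
$$\psi_\e(x)=\min\{s:\ x\in D_s\},\qquad x\in U .$$
This function is LSC. It lies between $C_k$ and $C_{k+\e R}$, and so takes its values in $]0,R[$.

Let $\varphi$, $y$, $p$ be as in the statement. We may assume $\varphi(y)=\psi_\e(y)=:s$. Put $Y=D^2\varphi(y)$.

We first move forward. If $z\in P_{\ell(s)}$ and $t>0$ is small, (\ref{mink}) gives $y+tz\in D_{s+t}$. Hence $\varphi(y+tz)\leq s+t$, and $p\cdot z\leq1$. This shows that $p\in K_{\ell(s)}$.

We next move backward. By (\ref{mink}), for small $t>0$ there is $e_t$ with
$$y-te_t\in D_{s-t},\qquad te_t\in D(s-t,s)\subset tP_{\ell(s)} .$$
The vectors $e_t$ are bounded, and $\varphi(y-te_t)\leq s-t$. Taylor's formula gives
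\begin{equation}\label{back1}
t+\frac{t^2}2\langle Ye_t,e_t\rangle+o(t^2)\leq t\,p\cdot e_t .
\end{equation}
By (\ref{lip}), the point $(1+\e\tau/\Lambda)p$ belongs to $K_{\ell(s-\tau)}$ for small $\tau\geq0$. Therefore
\begin{equation}\label{back2}
t\,p\cdot e_t\leq\int_0^t\gamma_{\ell(s-\tau)}(p)\,d\tau\leq\int_0^t\frac{d\tau}{1+\e\tau/\Lambda}=t-\frac{\e t^2}{2\Lambda}+O(t^3).
\end{equation}
Let $e\in P_{\ell(s)}\subset P_k$ be a limit point of $e_t$ as $t\to0$. By (\ref{back1}) and (\ref{back2}),
$$p\cdot e=1,\qquad\langle Ye,e\rangle\leq-\e/\Lambda .$$
For $p'\in K_{\ell(s)}$ we have $e\cdot p'\leq1=e\cdot p$. So $p\in\partial K_{\ell(s)}$, which gives $H(p)=\ell(s)$ and $\gamma_k(p)\geq\gamma_{\ell(s)}(p)=1$. This proves (ii) and the first two assertions of (i).

Finally, $D_s$ is convex, it contains $y$, and $\varphi\leq s$ on $D_s$ near $y$. Hence $p\cdot(x-y)\leq0$ for all $x\in D_s$. Since $D_s\supset sP_{k+\e R}$ and $s\geq C_k(y)$, the last assertion of (i) follows.\fin

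\section{Absolute minimality and uniqueness}

\begin{theo}\label{thmain}
Assume (H1) and (H2). For a USC function $u$ on $\Omega$, the following are equivalent:
\begin{itemize}
\item[(a)] $u$ is a subsolution of (\ref{aron});
\item[(b)] $u$ satisfies comparison with cones from above;
\item[(c)] $u$ is locally Lipschitz and is an absolute subminimizer.
\end{itemize}
\end{theo}

The new implication is (a)$\Rightarrow$(b). The others are essentially known, and are proved in the appendix. We need a lemma which keeps the contact points away from the critical points of $H$.

\begin{lemme}\label{lemcrit}
Let $u$ be USC on a compact set $\overline V$, and put $\Phi(k)=\max_{\overline V}(u-C_k)$. Suppose that $\Phi$ is differentiable at some $k>0$, and that $\Phi(k)$ is attained at $x\neq0$. Then no $p\in K_k$ with $p\cdot x=C_k(x)$ is critical.
\end{lemme}

\noindent{\em Proof.} Any such $p$ lies on $\partial K_k$, so $H(p)=k>0$. If $H$ is convex, its critical points are minimizers, and we are done.

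Suppose that $H$ is $C^1$. There is $L>0$ such that, for $k'<k$ close to $k$,
$$C_k(x)-C_{k'}(x)\leq\Phi(k')-\Phi(k)\leq L(k-k').$$
Choose $p'\in K_{k'}$ with $p'\cdot x=C_{k'}(x)$, and let $p''=p'+L(k-k')x/|x|^2$. Then $p''\cdot x\geq C_k(x)$, so $p''$ is not interior to $K_k$. Hence $H(p'')-H(p')\geq k-k'$. We apply the mean value theorem, and take a limit point $p_0$ of $p'$ as $k'\uparrow k$. This gives
$$p_0\in K_k,\qquad p_0\cdot x=C_k(x),\qquad\nabla H(p_0)\cdot x\geq|x|^2/L>0 .$$

Suppose now that $p\in K_k$, $p\cdot x=C_k(x)$ and $\nabla H(p)=0$. For $0<\theta<1$, the point $p_\theta=(1-\theta)p_0+\theta p$ lies on $\partial K_k$, so $H(p_\theta)=k$. By (H1),
$$H(p_\theta+\theta tx)\leq\max\{H(p_0),H(p+tx)\}=k+o(t)\quad\text{as }t\downarrow0 .$$
Thus $\nabla H(p_\theta)\cdot x\leq0$. Letting $\theta\to0$ contradicts $\nabla H(p_0)\cdot x>0$.\fin

\noindent{\em Proof of Theorem \ref{thmain}, (a)$\Rightarrow$(b).} Suppose that (b) fails. After a translation, there are an open set $V\Subset\Omega$ with $0\notin V$, and $k\geq0$, such that
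\begin{equation}\label{fail}
\max_{\overline V}(u-C_k)>\max_{\partial V}(u-C_k).
\end{equation}
By (\ref{dini}), this persists when $k$ is slightly increased. The function $\Phi$ of Lemma \ref{lemcrit} is monotone, hence differentiable almost everywhere. So we may assume that $k>0$ and that $\Phi$ is differentiable at $k$.

Let $E$ be the set where the left side of (\ref{fail}) is attained. It is a compact subset of $V$. Fix $R>\max_{\overline V}C_{k+1}$, and let $\psi_\e$ be given by Proposition \ref{propbar}. These functions are defined on $V$.

\medskip
\noindent{\bf Claim.} {\em There is $m>0$ with the following property. If $\e<m$, $\dist(y,E)<m$, $\varphi\in C^2$, and $\psi_\e-\varphi$ has a local minimum at $y$, then $|q|\geq m$ for all $q\in\partial H(\nabla\varphi(y))$.}

\medskip
Otherwise there are $\e_n\to0$, points $y_n\to x\in E$, gradients $p_n$ of test functions for $\psi_{\e_n}$ at $y_n$, and $q_n\in\partial H(p_n)$ with $q_n\to0$. By Proposition \ref{propbar}(i) and (\ref{dini}), a subsequence of $p_n$ tends to some $p\in K_k$ with
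$$\gamma_k(p)\geq1,\qquad p\cdot x\geq C_k(x)\gamma_k(p)\geq C_k(x).$$
Since $\partial H$ has a closed graph, $p$ is critical. This contradicts Lemma \ref{lemcrit} and proves the claim.

\medskip
We decrease $m$ so that $m\leq1/R$ and $O=\{\dist(\cdot,E)<m\}\Subset V$. Let $\e<m$, and let $\psi_\e-\varphi$ have a local minimum at $y\in O$. By the claim, $p=\nabla\varphi(y)$ is not critical. By Lemma \ref{lemnormal}, the vector $e$ of Proposition \ref{propbar}(ii) is a positive multiple of some $q\in\partial H(p)$. With $d=\max_{z\in P_k}|z|$ we obtain
$$\langle D^2\varphi(y)q,q\rangle=\frac{|q|^2}{|e|^2}\langle D^2\varphi(y)e,e\rangle\leq-\frac{\e m^2}{\Lambda d^2}=:-c .$$
Thus $A^-(\nabla\psi_\e,D^2\psi_\e)\leq-c$ in $O$, while $A^+(\nabla u,D^2u)\geq0$.

We apply Theorem \ref{thcomp} with $f=-c$. Since $u-\psi_\e$ is the difference of a USC and an LSC function on the compact set $\overline O$, it gives
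$$\sup_O\,(u-\psi_\e)\leq\max_{\partial O}\,(u-\psi_\e).$$
As $\e\to0$, $\psi_\e$ tends uniformly to $C_k$ on $\overline O$. Hence $\sup_O(u-C_k)\leq\max_{\partial O}(u-C_k)$. This is impossible, because $E\subset O$ and $\partial O\subset V\setminus E$.\fin

\begin{cor}\label{cormin}
Assume (H1) and (H2). The solutions of (\ref{aron}) are exactly the absolute minimizers.
\end{cor}

\noindent{\em Proof.} Applied to $-v$ and to the Hamiltonian $H(-p)$, Theorem \ref{thmain} shows that the supersolutions are the absolute superminimizers. An absolute minimizer is clearly both a subminimizer and a superminimizer.

Conversely, suppose that $u$ is both, and let $w$ be a competitor in $V$. We use the first property on the open set $\{w<u\}$ and the second on $\{w>u\}$. On $\{w=u\}$ we have $\nabla u=\nabla w$ almost everywhere. So $u$ is an absolute minimizer.\fin

For uniqueness we use the following theorem of Armstrong, Crandall, Julin and Smart \cite{ACJS}. {\em Let $H$ be convex with $\min H=H(0)=0$, and suppose that $\{H=0\}$ is bounded and has empty interior. If $V$ is bounded and open, and $u,v\in C(\overline V)$ are respectively an absolute subminimizer and an absolute superminimizer in $V$, then $\max_{\overline V}(u-v)=\max_{\partial V}(u-v)$.}

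\begin{cor}\label{coruniq}
Let $\Omega$ be bounded, and let $H$ be convex with bounded sublevel sets. Suppose that the set of minimizers of $H$ has empty interior. If $u$ and $-v$ are USC on $\overline\Omega$, $u$ is a subsolution of (\ref{aron}) and $v$ is a supersolution, then
$$\max_{\overline\Omega}(u-v)=\max_{\partial\Omega}(u-v).$$
In particular the Dirichlet problem has at most one solution. If the set of minimizers has an interior point, uniqueness fails.
\end{cor}

\noindent{\em Proof.} If the equality fails, the maximum points of $u-v$ form a compact subset of some open $V\Subset\Omega$. By Theorem \ref{thmain}, $u$ and $v$ are continuous on $\overline V$, and are respectively an absolute subminimizer and superminimizer. This contradicts the theorem just quoted.

If $p_0$ is interior to the set of minimizers, then $p_0\cdot x+\chi(x)$ is a solution for every $\chi\in C_c^\infty(\Omega)$ with small gradient.\fin

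\section{The parabolic problem and the case $\R^N\times]0,T[$}

Let $\Omega$ be any open set and $Q_T=\Omega\times]0,T[$. The parabolic boundary of $Q_T$ is $\Gamma_T=(\partial\Omega\times[0,T])\cup(\overline\Omega\times\{0\})$. We consider USC subsolutions and LSC supersolutions, that is, functions satisfying respectively
\begin{equation}\label{par}
u_t\leq F^+(\nabla u,D^2u)+f,\qquad v_t\geq F^-(\nabla v,D^2v)+f .
\end{equation}
These inequalities are understood as in Definition \ref{defvisc}, with test functions of class $C^2$ in $z=(x,t)$.

\begin{theo}\label{thpar}
Assume (F1) and (F2), and let $f$ be uniformly continuous. Let $u$ be a bounded subsolution and $v$ a bounded supersolution in $Q_T$. Suppose that
$$\lim_{\delta\to0}\ \sup\{u(z)-v(z'):\ |z-z'|\leq\delta,\ \dist(z,\Gamma_T)\leq\delta\}\leq0 .$$
Then $u\leq v$ in $Q_T$.
\end{theo}

When $\Omega$ is bounded, the assumption says that $u^*\leq v_*$ on $\Gamma_T$, where the stars denote the semicontinuous envelopes.

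\medskip
\noindent{\em Proof.} For a symmetric matrix $\mathbf X$ of order $N+1$ with spatial block $X$, put
$$\widetilde F^\pm\bigl((p,\tau),\mathbf X\bigr)=F^\pm(p,X)-\tau,\qquad\widetilde g_i(p,\tau)=g_i(p).$$
The subspace associated with $(\widetilde g_i)$ is $\cN(p)\times\{0\}$. If a matrix vanishes on it, then its spatial block vanishes on $\cN(p)$. So $\widetilde F^\pm$ satisfy (F1) and (F2) in $\R^{N+1}$.

For $\kappa>0$, the function $u_\kappa=u-\kappa/(T-t)$ satisfies $\widetilde F^+\geq-f+\kappa/T^2$, while $v$ satisfies $\widetilde F^-\leq-f$. Moreover $u_\kappa\to-\infty$ uniformly as $t\to T$. Hence the number $\mu$ of Theorem \ref{thcomp}, for $O=Q_T$, is nonpositive. Thus $u_\kappa\leq v$, and we let $\kappa\to0$.\fin

Existence now follows from Perron's method.

\begin{theo}\label{thex}
Assume (F1), (F2) and $F^-\leq F^+$. Let $u_0$ and $f$ be bounded and uniformly continuous, on $\R^N$ and on $\R^N\times]0,T[$ respectively. There is a unique bounded continuous function $u$ which is both a subsolution and a supersolution of (\ref{par}) in $\R^N\times]0,T[$, and which tends uniformly to $u_0$ as $t\to0$.
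\end{theo}

\noindent{\em Proof.} Uniqueness follows from Theorem \ref{thpar}.

For $\delta>0$, let $u_0^\delta$ be a mollification of $u_0$ with $|u_0^\delta-u_0|\leq\delta$. Its first and second derivatives are bounded. The functions $F^\pm$ are locally bounded, by (F1) and $F^-\leq F^+$. So for $C_\delta$ large,
$$w_\delta^\pm=u_0^\delta\pm(\delta+C_\delta t)$$
are respectively a supersolution and a subsolution.

Let $\mathcal E$ be the set of bounded subsolutions $w$ such that
$$\limsup_{t\to0}\ \sup_x\,\bigl(w(x,t)-u_0(x)\bigr)\leq0 .$$
It contains $w_\delta^-$, and by Theorem \ref{thpar} its elements lie below $w_\delta^+$. Hence $u=\sup\mathcal E$ satisfies $|u-u_0|\leq2\delta+C_\delta t$ for every $\delta$.

We now use Lemmas 4.2 and 4.4 of \cite{CIL}, whose proofs need only (F1) and $F^-\leq F^+$. By the first, $u^*$ is a subsolution, so $u=u^*\in\mathcal E$. By the second, if $u_*$ were not a supersolution, a modification of $u$ in a small interior ball would give an element of $\mathcal E$ exceeding $u$ somewhere. So $u_*$ is a supersolution. Theorem \ref{thpar} gives $u^*\leq u_*$, and $u$ is continuous.\fin

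\begin{cor}
Theorems \ref{thpar} and \ref{thex} hold for equation (\ref{paron}) with any convex $H:\R^N\to\R$. In particular they hold for the parabolic infinity Laplace equation of any norm on $\R^N$.
\end{cor}

\noindent{\em Proof.} Take $F^\pm=A^\pm$. The verification of (F1) and (F2) in Section 2 did not use (H1). For the last assertion, $H$ is the dual norm in the normalized case, and half its square in the unnormalized case.\fin

\section{Appendix}

We prove here the remaining implications of Theorem \ref{thmain}. The arguments are of the kind used in \cite{CEG,GWY,CWY,ACJS}. We include them so that both cases of (H2) are covered without further assumptions.

We use the following fact, which follows by mollification from the convexity of $K_k$. If $w$ is locally Lipschitz and $H(\nabla w)\leq k$ almost everywhere in an open set, then $w(y)-w(x)\leq C_k(y-x)$ for every segment $[x,y]$ in that set.

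\subsection{Absolute subminimizers satisfy comparison with cones}

Assume (c), and suppose that (b) fails for $k$, $V$ and $b$. For a suitable constant $c$, the function $w=C_k(\cdot-b)+c$ is such that $V'=\{x\in V:\ u>w\}$ is nonempty and $V'\Subset V$. Since $H(\nabla w)\leq k$ almost everywhere, (c) gives $H(\nabla u)\leq k$ almost everywhere in $V'$.

Take $x\in V'$, and let $y$ be the first point of $\partial V'$ on the segment from $x$ to $b$. Then
$$u(x)-u(y)\leq C_k(x-y)=w(x)-w(y).$$
As $u(y)=w(y)$, this contradicts $x\in V'$.

\subsection{Consequences of comparison with cones}

Assume (b).

\medskip
{\em Lipschitz continuity.} Suppose first that $u$ is bounded on a ball $B_{3r}\Subset\Omega$. For $k$ large, $C_k(z)\geq\operatorname{osc}_{B_{3r}}u$ when $|z|=2r$. For $b\in B_r$, comparison in $B_{2r}(b)\setminus\{b\}$ then gives $u\leq u(b)+C_k(\cdot-b)$ on $B_r$. So $u$ is Lipschitz on $B_r$.

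In general, constants satisfy (b), and hence so does the locally bounded function $\max(u,-n)$. It is therefore locally Lipschitz. If $-n<u(x)$, it coincides with $u$ near $x$. Thus $u$ is locally Lipschitz.

\medskip
{\em Steep points.} Let $\ell>0$. We call $x$ {\em $\ell$-steep} if, for every $k\in[0,\ell[$, every neighbourhood of $x$ contains points $b,b'$ with $u(b')-u(b)>C_k(b'-b)$. The $\ell$-steep points form a closed subset of $\Omega$.

Let $\widetilde C_\ell=\sup_{k<\ell}C_k$. This is the support function of the open set $\{H<\ell\}$, so $C_k(z)<\widetilde C_\ell(z)$ for $k<\ell$ and $z\neq0$. If $x$ is $\ell$-steep and $\overline{B_r(x)}\subset\Omega$, there is $z$ such that
\begin{equation}\label{steep}
|z|=r,\qquad u(x+z)-u(x)\geq\widetilde C_\ell(z).
\end{equation}
Indeed, for $b,b'$ as above, comparison in $B_r(x)\setminus\{b\}$ gives $y\in\partial B_r(x)$ with $u(y)-u(b)>C_k(y-b)$. We let $b\to x$, and then $k\uparrow\ell$.

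\medskip
{\em Proof of (b)$\Rightarrow$(a).} Let $u-\varphi$ have a local maximum at $x$, and put $p=\nabla\varphi(x)$, $X=D^2\varphi(x)$. If $p$ is critical, then $A^+(p,X)\geq0$.

Otherwise $\ell=H(p)>0$. For $k<\ell$ there is $\xi$ with $p\cdot\xi>C_k(\xi)$, and then $u(x)-u(x-t\xi)>C_k(t\xi)$ for small $t>0$. So $x$ is $\ell$-steep. By (\ref{steep}) and the first assertion of Lemma \ref{lemnormal}, there are $z_r$ with $|z_r|=r$ and
$$p\cdot z_r+\tfrac12\langle Xz_r,z_r\rangle+o(r^2)\geq\widetilde C_\ell(z_r)\geq p\cdot z_r .$$
A limit point $e$ of $z_r/r$ as $r\to0$ satisfies $\langle Xe,e\rangle\geq0$ and $p\cdot e\geq\widetilde C_\ell(e)$. By Lemma \ref{lemnormal}, $e$ is a positive multiple of an element of $\partial H(p)$. Hence $A^+(p,X)\geq0$.

\medskip
{\em Proof of (b)$\Rightarrow$(c).} Let $w\leq u$ be a competitor in $V$, with $k=\esssup_VH(\nabla w)<\infty$, and let $\ell>k$. It suffices to show that $V$ contains no $\ell$-steep point, since then $H(\nabla u)<\ell$ almost everywhere in $V$.

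Suppose the contrary. The function $u-w$ is nonnegative and vanishes on $\partial V$. So its maximum over the $\ell$-steep points of $V$ is attained, at some $x$. Take $r$ with $\overline{B_r(x)}\subset V$, and $z$ as in (\ref{steep}). Let $t_0$ be the largest $t\in[0,1]$ such that $x+tz$ is $\ell$-steep, and put
$$\phi(t)=u(x+tz)-u(x)-t\,\widetilde C_\ell(z).$$
Then $\phi(0)=0\leq\phi(1)$. If $t_0<1$, then $\phi$ is strictly decreasing on $[t_0,1]$, because no $x+tz$ with $t>t_0$ is $\ell$-steep. In all cases, therefore, $t_0>0$ and $\phi(t_0)\geq0$. Thus
$$u(x+t_0z)-u(x)\geq\widetilde C_\ell(t_0z)>C_k(t_0z)\geq w(x+t_0z)-w(x).$$
This contradicts the choice of $x$, and completes the proof of Theorem \ref{thmain}.\fin

\end{document}
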